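\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\eps}{\varepsilon}
\newcommand{\form}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Reg}{Reg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{inputt}[theorem]{Input}
\theoremstyle{definition}
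\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Splitting \'etale points and continuous rational maps]
{Splitting \'etale points,\\ continuous rational maps into spheres,\\
and stratified-algebraic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map from a compact nonsingular real algebraic variety to the circle is a
limit of regular maps exactly when its mod $2$ cohomology class is
algebraic. We prove that the same condition characterizes the limits of
continuous rational maps into a sphere of any dimension. The proof also
covers singular varieties and Grassmannian targets. It shows that
Stiefel--Whitney classes are the only obstruction to a stratified-algebraic
structure on a vector bundle, which proves the conjecture of Kucharz and
Kurdyka comparing stratified-algebraic and topological $K$-theory. Much as
in Ormsby's computation of $\pi_0$ of the motivic sphere, we first
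realize a map over a finite extension of the function field, and then use
the trace form to return to the function field itself. We also show that the
maps obtained cannot always be taken nice, and thereby disprove the
Kucharz--Kurdyka conjecture on submanifolds with trivial normal bundle in
every codimension $p\ge2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Ivanov's theorem}\label{sec:ivanov}
Let $X$ be a compact nonsingular real algebraic variety, and let $s_p$
generate $H^p(S^p;\Z/2)$. A continuous map $f\colon X\to S^1$ is a uniform
limit of regular maps if and only if $f^*s_1$ is Poincar\'e dual to an
algebraic cycle \cite{Ivanov}, \cite[\S13.3]{BCR}. This fails already for
$S^2$: all mod $2$ classes on $S^1\times S^1$ are algebraic, yet every
regular map $S^1\times S^1\to S^2$ is null-homotopic \cite[Ch.~13]{BCR}.
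Kucharz \cite{K09,K14} found that rational maps which extend continuously
are much more flexible. It has since been an open problem to decide which
maps $X\to S^p$ they approximate.

We solve this problem by an argument with a parallel in motivic homotopy theory.
Ormsby \cite{Ormsby} computes $\pi_0$ of the motivic sphere over a field $F$
with three moves. (O1) Pontryagin--Thom and transversality put a class in
\'etale position, so that it is carried by finite separable extensions of
$F$. (O2) Such data are measured by their trace forms. (O3) Every \'etale
class is split: knowing the trace form, one can rewrite the class with data
defined over $F$. In brief, \emph{solve the problem over a finite extension,
and let the trace form bring the solution down.} Our argument has a similar shape, with
$F$ the function field of $X$.

\subsection{The obstruction}
From now on (co)homology has coefficients in $\Z/2$ unless stated otherwise.
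For $V$ compact and nonsingular, $H^*_\alg(V)\subseteq H^*(V)$ is the
subring of classes dual to algebraic cycles.

\begin{definition}\label{def:main}
Let $X$ be a compact real algebraic variety, possibly singular. A map on $X$
is \emph{regulous} if it is continuous and its restriction to each
irreducible Zariski closed $Z\subseteq X$ is regular on a nonempty Zariski
open subset of $Z$. A class $u\in H^*(X)$ is \emph{algebraic on strata} if
each such $Z$ has a resolution of singularities $\rho\colon V\to Z$ with
$\rho^*u\in H^*_\alg(V)$.
\end{definition}

Regulous maps are also called stratified-regular. The choice of resolution
does not matter: two resolutions are dominated by a third, and
$\sigma_*\sigma^*=\mathrm{id}$ for a birational regular map $\sigma$ of
compact nonsingular varieties. If $X$ is nonsingular, then ``algebraic on
strata'' just means algebraic, and ``regulous'' just means continuous and
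rational \cite{KN}.

Let $\D$ be $\R$, $\C$ or $\mathbb H$, and let $G_r(\D^n)$ be the
Grassmannian, viewed as a real variety. A topological $\D$-vector bundle of
rank $r$ on $X$ \emph{admits a stratified-algebraic structure} if it is
classified by a regulous map to some $G_r(\D^n)$ \cite{KK18}.

\subsection{Results}

\begin{theorem}\label{thm:main}
Let $X$ be a compact real algebraic variety, and let $Y$ be a sphere $S^p$,
$p\ge1$, or a Grassmannian $G_r(\D^n)$. For a continuous map
$f\colon X\to Y$ the following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is a uniform limit of regulous maps;
\item[(b)] $f$ is homotopic to a regulous map;
\item[(c)] every class in $f^*H^*(Y)$ is algebraic on strata.
\end{enumerate}
\end{theorem}

For nonsingular $X$ and spherical targets we also control derivatives.

\begin{theorem}\label{thm:smooth}
Let $X$ be compact and nonsingular, and let $0\le k<\infty$. A $C^k$ map
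$f\colon X\to S^p$ is a $C^k$ limit of rational maps of class $C^k$ if and
only if $f^*s_p\in H^p_\alg(X)$.
\end{theorem}

Let $\Gamma_\D(X)$ be the subgroup of the topological $K$-group $K_\D(X)$
generated by the bundles of constant rank, modulo the subgroup generated by
those among them that admit a stratified-algebraic structure. Kucharz and
Kurdyka conjectured that this group is always finite, and proved it for
$\dim X\le8$ \cite{KK18,KK20}.

\begin{theorem}\label{thm:bundles}
Let $X$ be a compact real algebraic variety. A topological $\D$-vector
bundle $\xi$ of constant rank on $X$ admits a stratified-algebraic structure
if and only if the Stiefel--Whitney classes of the underlying real bundle
are algebraic on strata. If $a\ge0$ and $2^a\dim_\R\D\ge\dim X$, then
$\xi^{\oplus2^a}$ always admits such a structure. Hence $\Gamma_\D(X)$ is
finite and is killed by $2^a$.
\end{theorem}

The last result explains why the usual construction of continuous rational
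maps could not prove Theorem~\ref{thm:main}. Let $X$ be nonsingular. A
continuous rational map $h\colon X\to S^p$ is \emph{nice} if the set of
points where $h$ is not regular does not map onto $S^p$. Call a compact
smooth submanifold of $X$ \emph{weakly algebraic} if it is a nonsingular
Zariski locally closed subvariety. Nice maps correspond, under
Pontryagin--Thom, to framed weakly algebraic submanifolds \cite{K09}.
Conjecture B$(p)$ of \cite{KK16} asserts that a compact submanifold of
codimension $p$ with trivial normal bundle and algebraic bordism class
(\S\ref{sec:bordism}) can be made weakly algebraic by a small isotopy.

\begin{theorem}\label{thm:nice}
For every $p\ge2$ there are a compact connected nonsingular real algebraic
variety $X$ and a smooth map $f\colon X\to S^p$ such that:
\begin{enumerate}
\item[(i)] $f$ is a limit of continuous rational maps, but is not homotopic
to a nice one;
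\item[(ii)] a regular fiber of $f$ has trivial normal bundle and algebraic
bordism class, but is not isotopic to a weakly algebraic submanifold;
\item[(iii)] $f^*s_p$ is nevertheless dual to a weakly algebraic submanifold
with trivial normal bundle.
\end{enumerate}
\end{theorem}

By (ii), Conjecture B$(p)$ is false for all $p\ge2$. By (i) and (iii), the
cohomological criterion for approximation by nice maps proposed in
\cite{KK16} fails as well.

\subsection{The dictionary}
The table shows what corresponds to each ingredient of \cite{Ormsby}. Our
argument resembles that paper in outline but uses none of its theorems.

\begin{center}\small
\begin{tabular}{p{0.30\textwidth}p{0.44\textwidth}p{0.15\textwidth}}
\toprule
motivic & real algebraic & here\\
\midrule
base field & $F=\R(V)$ & \\
framed correspondence & bordism class of the graph of $f$
 & Lem.~\ref{lem:bordism}\\
(O1) \'etale support & a regular diffeomorphism $W\to V$
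 & Prop.~\ref{prop:position}\\
extension with a unit & $K=\R(W)$ with $a\in K^\times$ & \\
(O2) trace form & $\tr_{K/F}\form1$ has all signatures $1$
 & Prop.~\ref{prop:trace}\\
(O3) \'etale classes are split & $a$ is approximated from $F^\times$
 & Thm.~\ref{thm:split}\\
(no counterpart) & gluing over the strata & \S\ref{sec:glue}\\
\bottomrule
\end{tabular}
\end{center}

The splitting is done by different means. Ormsby moves an \'etale point in a
pencil of rational functions. We need a motion that is uniformly small on
$V$, and we obtain it from the real valuations of $F$.

\subsection{Relation to other work}
The necessity of the cohomological condition is due to Kucharz \cite{K09}
and Kucharz--Kurdyka \cite{KK18}. Its sufficiency for $Y=S^p$ was known for
$p=1$, for $X$ a sphere, and for $\dim X=p$ \cite{K09,K14}; see \cite{KK16}
for further cases. For nonsingular $X$ with $\dim X<2p$ it follows by
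combining \cite{K14} with Benoist's approximation theorem for submanifolds
\cite[Thm.~0.6]{Benoist}. These arguments all produce nice maps. For
nonsingular $X$, Kucharz \cite{K24} proved that regulous approximability
depends only on the homotopy class, following the analogous theorem of
Bochnak--Kucharz \cite{BK} for regular maps. Those results do not say which
homotopy classes occur. For the larger class of piecewise-regular maps there
is no obstruction at all \cite{BilK}.

Banecki recently proved that compact submanifolds of $\R^n$ have nonsingular
algebraic approximations in $\R^n$ \cite{Ban1}. In \cite{Ban2} he disproved
a conjecture related to B$(p)$, using a $4$-manifold in a $6$-dimensional
variety. He notes there that B$(p)$ remains open, and raises the possibility
of a disproof. Like his work, and like \cite{AK93,Benoist}, our
counterexample draws its obstruction from the complexification.

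Section~\ref{sec:position} applies standard Nash--Tognoli theory. The ring
used in \S\ref{sec:split} is the real holomorphy ring studied by Becker and
Sch\"ulting \cite{Becker,Schulting}. The new ingredients are the Splitting
Theorem, its use on every stratum, and the lens space obstruction of
\S\ref{sec:nice}.

\subsection{Conventions}
Real algebraic varieties are affine and regular maps are as in \cite{BCR}.
Nonsingular varieties have pure dimension. Script letters $\cX,\cZ$ denote
schemes over $\R$. On compact nonsingular varieties, algebraic classes are
preserved by products and by pullback and pushforward along regular maps,
and they include the Stiefel--Whitney classes of algebraic bundles
\cite{BH,AK,BCR}.

The letter $Y$ always denotes a sphere or a Grassmannian, inside a Euclidean
space $E$. For $S^p$ we take $E=\R^{p+1}$. For $G_r(\D^n)$ we take the space
of Hermitian matrices, and identify a subspace with the orthogonal
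projection onto it. In both cases $H^*(Y)=H^*_\alg(Y)$, because the
cohomology of a Grassmannian is generated by the Stiefel--Whitney classes of
its tautological bundle.

\section{Bordism and \'etale position}\label{sec:position}

\subsection{Algebraic bordism classes}\label{sec:bordism}
Let $V$ be compact and nonsingular. An unoriented bordism class of $V$ is
\emph{algebraic} if it contains a regular map from a compact nonsingular
variety.

\begin{inputt}[Nash--Tognoli for maps {\cite{BT}, \cite[Thm.~2.8.4]{AK}}]
\label{inp:nt}
Let $\varphi\colon M\to V$ be a smooth map from a closed manifold whose
bordism class is algebraic. There are a compact nonsingular variety $W$, a
diffeomorphism $\theta\colon M\to W$ and a regular map $\psi\colon W\to V$
such that $\psi\theta$ lies in any prescribed $C^\infty$ neighborhood of
$\varphi$.
\end{inputt}

The hypothesis can be tested in homology. We include the argument for
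completeness; compare \cite{IS}.

\begin{lemma}\label{lem:bordism}
Suppose that $\varphi_*(u\cap[M])$ is algebraic for every monomial $u$ in
the Stiefel--Whitney classes of $M$. Then the bordism class of $\varphi$ is
algebraic.
\end{lemma}

\begin{proof}
The classes $\varphi_*(u\cap[M])$ are additive bordism invariants, and they
are algebraic for an algebraic bordism class. Extend a homogeneous basis of
the algebraic homology of $V$ to a homogeneous basis $(v_i)$ of $H_*(V)$.
Represent $v_i$ by a map $V_i\to V$ from a closed manifold \cite{Thom}. When
$v_i$ is algebraic, use a regular map obtained by resolving a cycle. These
maps form a basis of the bordism of $V$ over the unoriented bordism ring
\cite[\S17]{CF}, so
\[
[\varphi]=\sum_i\,[N_i\times V_i\to V]
\]
for closed manifolds $N_i$. We may take the $N_i$ to be nonsingular
varieties \cite{Milnor}. After subtracting the terms with $v_i$ algebraic,
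we may assume that only nonalgebraic $v_i$ occur, and that no $N_i$ which
occurs is a boundary.

Suppose the sum is not empty. Let $e$ be the least dimension of an $N_i$,
and let $u$ have degree $e$. A term with $\dim N_i>e$ contributes nothing to
$\varphi_*(u\cap[M])$, since then $\dim V_i<\dim M-e$. Thus
\[
\varphi_*(u\cap[M])=\sum_{\dim N_i=e}u[N_i]\,v_i .
\]
This class is algebraic, so all its coefficients vanish. Hence the $N_i$ of
dimension $e$ have no nonzero Stiefel--Whitney number. They are boundaries
by \cite{Thom}, a contradiction.
\end{proof}

\subsection{\'Etale position}

\begin{proposition}\label{prop:position}
Let $f\colon V\to Y$ be continuous with $f^*H^*(Y)\subseteq H^*_\alg(V)$,
and let $\eps>0$. There are a compact nonsingular variety $W$ and regular
maps $\pi\colon W\to V$ and $g\colon W\to Y$ such that $\pi$ is a
diffeomorphism and $|g-f\pi|<\eps$.
\end{proposition}

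\begin{proof}
We may assume that $f$ is smooth. Put
$\varphi=(\mathrm{id},f)\colon V\to V\times Y$. If $(e_i)$ and $(e_i^\vee)$
are Poincar\'e dual bases of $H^*(Y)$, then $\varphi_*[V]$ is dual to
$\sum_if^*e_i\times e_i^\vee$, which is algebraic. For a monomial $u$ in the
Stiefel--Whitney classes of $V$, the class
$\varphi_*(u\cap[V])=(u\times1)\cap\varphi_*[V]$ is then algebraic too.
Lemma~\ref{lem:bordism} and Input~\ref{inp:nt} give $W$, $\theta$ and a
regular map $\psi=(\pi,g)$ with $\psi\theta$ close to $\varphi$. The map
$\pi\theta$ is $C^1$ close to the identity, so it is a diffeomorphism, and
$g\pi^{-1}$ is close to $f$.
\end{proof}

In general $\pi^{-1}$ is not rational. The next two sections replace
$g\pi^{-1}$ by a rational map.

\section{The trace form}

Let $K$ be a finite \'etale algebra over a field $F$. By the theorem of
Hermite and Sylvester, the signature of the trace form $\tr_{K/F}\form1$ at
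an ordering of $F$ is the number of $F$-homomorphisms from $K$ to the
corresponding real closure.

\begin{definition}
The algebra $K/F$ is \emph{single-sheeted} if $\tr_{K/F}\form1$ has
signature $1$ at every ordering of $F$.
\end{definition}

This property is preserved by extension of the field $F$.

\begin{lemma}[Parity]\label{lem:parity}
Let $K=K_1\times\dots\times K_m$ be single-sheeted over $F$, with the $K_j$
fields. If $K_1$ is formally real, then $K_1$ has odd degree and all other
factors have even degree. In particular, at most one factor is formally
real.
\end{lemma}

\begin{proof}
A real closure $R$ of $K_1$ is also a real closure of $F$. Let $n_j$ be the
number of $F$-embeddings $K_j\to R$. Then $n_1\ge1$ and $\sum n_j=1$.
Moreover $n_j\equiv[K_j:F]\pmod2$, since the other embeddings into
$R(\sqrt{-1})$ come in conjugate pairs.
\end{proof}

We pass between points and orderings by the Artin--Lang theorem
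\cite[Chs.~4 and~7]{BCR}. It says that finitely many nonzero rational
functions on an irreducible nonsingular variety take prescribed nonzero
signs at some point if and only if they take those signs at some ordering of
the function field.

\begin{proposition}\label{prop:trace}
Let $\pi\colon W\to V$ be a regular map of compact nonsingular varieties
which is a diffeomorphism, with $V$ irreducible. Then $W$ is irreducible,
and $\R(W)/\R(V)$ is single-sheeted.
\end{proposition}

\begin{proof}
Put $F=\R(V)$, and let $K$ be the product of the function fields of the
irreducible components of $W$. Each component dominates $V$ and has the same
dimension, so $K\cong F[t]/(P)$ for a monic separable polynomial $P$.
Diagonalize $\tr_{K/F}\form1\cong\form{d_1,\dots,d_n}$. For $x$ in a
nonempty Zariski open subset of $V$, the fiber $\pi^{-1}(x)$ is in bijection
with the real roots of $P(x,t)$, and the number of these is the signature of
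$\form{d_1(x),\dots,d_n(x)}$. This signature is therefore $1$. By
Artin--Lang it is $1$ at every ordering of $F$. All factors of $K$ are
formally real, so there is only one, by Lemma~\ref{lem:parity}.
\end{proof}

\section{Splitting: descent to the function field}\label{sec:split}

\begin{theorem}[Splitting Theorem]\label{thm:split}
Let $\pi\colon W\to V$ be as in Proposition~\ref{prop:trace}, and put
$F=\R(V)\subseteq K=\R(W)$. For every $a\in K$ and every real $\eps>0$ there
is $b\in F$ such that
\[
|a-b\circ\pi|\le\eps\,|a|
\]
on a nonempty Zariski open subset of $W$.
\end{theorem}

The error is relative, so $b$ must reproduce the zeros and poles of $a$
along every real arc. The norm of $a$ does not do this, because it also
picks up zeros from the nonreal sheets of $\pi$. We will use
Lemma~\ref{lem:parity} to tell the real sheet from the others at each real
valuation.

\subsection{Bounded elements}
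For a formally real field $L\supseteq\R$, let $H(L)$ be the ring of those
$a\in L$ for which there is an integer $n$ with $|a|\le n$ in every ordering
of $L$. The following fact is classical \cite{Becker,Schulting}.

\begin{lemma}\label{lem:prufer}
For each prime $\fq$ of $H(L)$, the ring $H(L)_\fq$ is a valuation ring of
$L$ with formally real residue field.
\end{lemma}

\begin{proof}
For $a\in L^\times$, the elements $1/(1+a^2)$, $a/(1+a^2)$ and $a^2/(1+a^2)$
lie in $H(L)$. The first and third add up to $1$, so one of them is not in
$\fq$. Dividing the second by it shows that $a$ or $a^{-1}$ lies in
$H(L)_\fq$. An element $1+\sum a_i^2$ has its inverse in $H(L)$, so it never
lies in the maximal ideal of $H(L)_\fq$.
\end{proof}

Put $A=H(F)\subseteq B=H(K)$. As $V$ and $W$ are compact, these rings
contain the regular functions on $V$ and on $W$ respectively. Let $\Omega$
be the space of orderings of $K$. It is compact in the topology generated by
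the sets $\{\alpha:c>_\alpha0\}$, $c\in K$. For $h\in B$ and
$\alpha\in\Omega$, let $\hat h(\alpha)$ be the real number infinitely close
to $h$ in the ordering $\alpha$. Then $h\mapsto\hat h$ is an $\R$-algebra
homomorphism $B\to C(\Omega,\R)$. Write
\[
\fP_\alpha=\{h\in B:\hat h(\alpha)=0\},\qquad \fp_\alpha=\fP_\alpha\cap A .
\]
These are maximal ideals with residue field $\R$.

\begin{proposition}\label{prop:local}
The map $\Spec B\to\Spec A$ is injective. For $\alpha\in\Omega$, with
$\fP=\fP_\alpha$ and $\fp=\fp_\alpha$, we have
\[
K^\times=F^\times\cdot B_\fP^\times
\qquad\text{and}\qquad
B_\fP=(A\smallsetminus\fp)^{-1}B .
\]
\end{proposition}

\begin{proof}
\emph{Step one: injectivity.} Let $\fq$ be a prime of $A$, and let $F^h$ be
the henselization of $F$ at the valuation ring $A_\fq$. The factors of
$K\otimes_FF^h$ correspond bijectively to the extensions of $A_\fq$ to $K$,
and they are the henselizations of $K$ at these extensions \cite{Endler}. If
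$\fQ$ lies over $\fq$, then $B_\fQ$ is such an extension, by
Lemma~\ref{lem:prufer}. The corresponding factor is formally real, since it
is a valued field with formally real residue field. But $K\otimes_FF^h$ is
single-sheeted over $F^h$, so it has at most one formally real factor. Hence
$\fq$ determines $B_\fQ$, and with it $\fQ$.

\emph{Step two: value groups.} Now take $\fq=\fp$. On regular functions on
$W$, the homomorphism $h\mapsto\hat h(\alpha)$ is evaluation at a point
$y\in W$. Put $x=\pi(y)$. Then $A_\fp$ dominates $\cO_{V,x}$. The
differential of $\pi$ at $y$ is bijective and both points are real, so
$\cO_{V,x}$ and $\cO_{W,y}$ have the same henselization. This gives a
homomorphism of $\cO_{V,x}$-algebras
\[
\cO_{W,y}\longrightarrow\cO_{V,x}^h\longrightarrow(A_\fp)^h\subseteq F^h .
\]
As $\cO_{W,y}\otimes_{\cO_{V,x}}F=K$, it extends to an $F$-embedding
$K\to F^h$. So $K\otimes_FF^h$ has a factor of degree one. By
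Lemma~\ref{lem:parity} this must be the formally real factor belonging to
$B_\fP$. Henselization does not change the value group, so $A_\fp$ and
$B_\fP$ have the same value group. This is the first equality.

\emph{Step three: localization.} Let $\fQ$ be a prime of $B$ with
$\fQ\cap A\subseteq\fp$. By step two, contraction is a bijection from the
primes of $B_\fP$ to those of $A_\fp$. So some prime $\fQ'\subseteq\fP$ has
$\fQ'\cap A=\fQ\cap A$, and $\fQ=\fQ'$ by step one. Thus
$(A\smallsetminus\fp)^{-1}B$ is local, with maximal ideal generated by
$\fP$. This is the second equality.
\end{proof}

\begin{lemma}\label{lem:sw}
For $h\in B$ and real $\eps>0$ there is $h'\in A$ with $|h-h'|<\eps$ in
every ordering of $K$.
\end{lemma}

\begin{proof}
Suppose that the functions $\hat c$, $c\in A$, do not separate two orderings
$\alpha$ and $\beta$. Then $\fp_\alpha=\fp_\beta$, so $\fP_\alpha=\fP_\beta$
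by Proposition~\ref{prop:local}, and therefore
$\hat h(\alpha)=\hat h(\beta)$. By the Stone--Weierstrass theorem, $\hat h$
lies in the uniform closure of $\{\hat c:c\in A\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
We may assume $a\ne0$. Fix $\alpha\in\Omega$. By the first equality of
Proposition~\ref{prop:local}, there is $c\in F^\times$ such that $c/a$ is a
unit of $B_{\fP_\alpha}$. By the second, we can multiply $c$ by an element
of $A\smallsetminus\fp_\alpha$ so that $c/a\in B\smallsetminus\fP_\alpha$.

Since $\Omega$ is compact, we obtain $c_1,\dots,c_m\in F$ such that the
elements $u_i=c_i/a$ lie in $B$ and $\sum\hat u_i^2$ has a positive minimum
on $\Omega$. Then $h_i=u_i/\sum_ju_j^2$ lies in $B$, and $\sum h_iu_i=1$.
Approximate $h_i$ by $h_i'\in A$ as in Lemma~\ref{lem:sw}, and put
$b=\sum h_i'c_i\in F$. We have
\[
b/a-1=\sum_i(h_i'-h_i)\,u_i .
\]
The $u_i$ are bounded, so for close enough approximations $|b/a-1|<\eps$ in
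every ordering of $K$. By Artin--Lang, the same inequality holds on a
nonempty Zariski open subset of $W$.
\end{proof}

\subsection{Spheres and Grassmannians}
Both targets have rational parametrizations in which a small relative error
in the parameters causes a uniformly small displacement.

\begin{proposition}\label{prop:generic}
Let $V$ be irreducible, compact and nonsingular, and let $f\colon V\to Y$ be
continuous with $f^*H^*(Y)\subseteq H^*_\alg(V)$. For every $\eps>0$ there
are a nonempty Zariski open set $U\subseteq V$ and a regular map
$c\colon U\to Y$ with $|c-f|<\eps$ on $U$.
\end{proposition}

\begin{proof}
Take $\pi$ and $g$ from Proposition~\ref{prop:position}. It suffices to find
a rational map $c$ from $V$ to $Y$ such that $c\pi$ is uniformly close to
$g$ on a nonempty Zariski open subset of $W$. Indeed, such a subset is dense
in the Euclidean topology, so the estimate persists wherever $c$ is regular.

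Let $Y=S^p$. We may assume that $g$ is not constant. Its stereographic
coordinates form a vector $a\in K^p$. Applying Theorem~\ref{thm:split} to
each coordinate gives $b\in F^p$ with $|a-b|\le\delta|a|$, for any chosen
$\delta>0$. Let $c$ have stereographic coordinates $b$. Then
\[
|c\pi-g|=\frac{2\,|a-b|}{\sqrt{1+|a|^2}\sqrt{1+|b|^2}}\le2\delta .
\]

Let $Y=G_r(\D^n)$. Choose $r$ generically independent columns of the matrix
$g$, and orthogonalize them without normalizing. This gives vectors
$v_1,\dots,v_r$ whose real coordinates lie in $K$, and which form an
orthogonal basis of the subspace $g(y)$ for general $y$. By
Theorem~\ref{thm:split} there are vectors $v_i'$ with real coordinates in
$F$ and $|v_i'-v_i|\le\delta|v_i|$. At a general point, the vectors
$v_i'/|v_i|$ are within $\delta$ of the orthonormal frame $(v_i/|v_i|)$. The
space of orthonormal frames is compact. So for small $\delta$ the $v_i'$ are
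independent, and their span $c$ is uniformly close to $g$.
\end{proof}

\section{Gluing over the strata}\label{sec:glue}

The map $c$ just constructed need not extend continuously to $V$. We correct
it with a rational retraction onto $Y$ which depends on an auxiliary point
of $Y$.

\begin{lemma}\label{lem:retract}
There is a map $R$ with values in $Y$, regular on a Zariski neighborhood of
$\Delta=\{(y,z)\in Y\times E:|y-z|\le\frac12\}$, such that $R(y,z)=z$
whenever $(y,z)\in\Delta$ and $z\in Y$. There is a constant $C\ge1$ with
\[
|R(y,z)-R(y,z')|\le C\,|z-z'|\qquad\text{for }(y,z),(y,z')\in\Delta .
\]
\end{lemma}

\begin{proof}
For the sphere, take the second point in which the line from $-y$ through
$z$ meets $Y$:
\[
R(y,z)=-y+\frac{2\langle y,y+z\rangle}{|y+z|^2}\,(y+z).
\]
For the Grassmannian, $z$ is injective on the image of $y$ when
$(y,z)\in\Delta$. Take the orthogonal projection onto the image of $zy$:
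\[
R(y,z)=zy\,(yz^2y+1-y)^{-1}\,yz .
\]
If $z\in Y$, then $zy$ and $z$ have the same image, so $R(y,z)=z$. The
estimate holds because $\Delta$ is compact with convex fibers over $Y$.
\end{proof}

\begin{inputt}[Koll\'ar--Nowak \cite{KN}]\label{inp:kn}
A regulous function on a Zariski closed subset of a real algebraic variety
extends to a regulous function on the whole variety.
\end{inputt}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiently close maps to $Y$ are homotopic, so (a) implies (b). Suppose
that $f$ is homotopic to a regulous map $h$, and let $Z\subseteq X$ be
irreducible and Zariski closed. By Hironaka's theorem there is a resolution
$\rho\colon V\to Z$ on which the rational map $h\rho$ has no indeterminacy.
Then $h\rho$ is regular, by continuity. Hence
$\rho^*f^*H^*(Y)\subseteq H^*_\alg(V)$, and (b) implies (c).

Assume (c). We prove by noetherian induction that, for every Zariski closed
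$Z\subseteq X$, the map $f|_Z$ is a uniform limit of regulous maps $Z\to Y$.
Let $Z\ne\varnothing$ and $0<\eps<\frac16$. Apply
Proposition~\ref{prop:generic} to a resolution of one irreducible component
of $Z$. After shrinking, we obtain a nonempty Zariski open set
$U\subseteq Z$ and a regular map $c\colon U\to Y$ with $|c-f|<\eps$. On
$Z'=Z\smallsetminus U$, induction gives a regulous map $h'\colon Z'\to Y$
with $|h'-f|<\eps$.

Extend $h'$ to a regulous map $\beta_0\colon Z\to E$ by Input~\ref{inp:kn}.
Choose a polynomial map $\beta_1\colon Z\to E$ with $|\beta_1-f|<\eps$, and
a regular function $q$ on $Z$ with zero set $Z'$. For $\lambda>0$ put
\[
\beta=\frac{\beta_0+\lambda q^2\beta_1}{1+\lambda q^2}.
\]
This is a regulous extension of $h'$, and $|\beta-f|<\eps$ on $Z$ when
$\lambda$ is large. Indeed, where $|\beta_0-f|<\eps$ this holds by
convexity. On the remaining compact set $q$ has no zero, so $\beta$
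converges uniformly to $\beta_1$ there.

Define $h\colon Z\to Y$ by
\[
h=R(c,\beta)\ \text{ on }U,\qquad h=h'\ \text{ on }Z'.
\]
On $U$ we have $|h-f|=|R(c,\beta)-R(c,f)|\le C\eps$. To check continuity,
let $x_0\in Z'$. For $x\in U$ near $x_0$ we have
$|c(x)-\beta(x_0)|<3\eps<\frac12$. Since $\beta(x_0)=h(x_0)$ lies in $Y$,
\[
|h(x)-h(x_0)|=\big|R(c(x),\beta(x))-R(c(x),\beta(x_0))\big|
\le C\,|\beta(x)-\beta(x_0)| .
\]
So $h$ is continuous. An irreducible closed subset of $Z$ either lies in
$Z'$, or has a nonempty Zariski open subset on which both $c$ and $\beta$
are regular. So $h$ is regulous, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundles}]
If $f\colon X\to G_r(\D^n)$ classifies $\xi$, then $f^*H^*(G_r(\D^n))$ is
the ring generated by the Stiefel--Whitney classes of $\xi$. So the first
assertion follows from Theorem~\ref{thm:main}.

The total class $w(\xi)$ is concentrated in degrees divisible by
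$\dim_\R\D$. Hence $w(\xi^{\oplus2^a})=w(\xi)^{2^a}$ is concentrated in
degrees divisible by $2^a\dim_\R\D$. On a compact nonsingular variety of
dimension at most $\dim X$, it therefore pulls back to $1$ plus a class of
top degree. A class of top degree is dual to a finite set of points, so it
is algebraic. This proves the second assertion. Finally, $\Gamma_\D(X)$ is
finitely generated because $X$ is a finite polyhedron.
\end{proof}

\section{Higher smoothness}

In this section $X$ is compact and nonsingular and $k\ge1$. A
\emph{$k$-regulous} map is a regulous map of class $C^k$. We use the
\L ojasiewicz inequality \cite[Cor.~2.6.7]{BCR} and the following result.

\begin{inputt}[{\cite[Th\'eor\`eme 6.4]{FHMM}}]\label{inp:fhmm}
A Zariski constructible subset of $\R^n$ which is closed in the Euclidean
topology is the zero set of a $k$-regulous function.
\end{inputt}

\begin{lemma}\label{lem:sign}
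For every regulous function $a$ on $X$ there is a $k$-regulous function with
the same sign as $a$ at every point.
\end{lemma}

\begin{proof}
By Input~\ref{inp:fhmm} there is a $k$-regulous function $\delta\ge0$ with
the same zeros as $a$. We show by noetherian induction that for each Zariski
closed $Z\subseteq X$ there is a $k$-regulous function $b$ on $X$ with
$ab>0$ on $Z\cap\{a\ne0\}$. For $Z=X$, the function $\delta b$ then proves
the lemma.

Choose a Zariski closed $Z'\subsetneq Z$ such that $a=u/v$ on
$Z\smallsetminus Z'$, where $u,v$ are polynomials and $v$ has no zero there.
Let $q$ be a polynomial with zero set $Z'$. Then $e=uvq^2$ vanishes on $Z'$
and has the sign of $a$ on $Z\smallsetminus Z'$. Let $b'$ be the function
given by induction for $Z'$, and let $S$ be the Euclidean closure of
$Z\cap\{ab'<0\}$. Every zero of $e$ on $S$ is a zero of $a$. So
$\delta^N\le C|e|$ on $S$, for some $N$ and $C$. For small $\lambda>0$ we
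get $\lambda\delta^N|b'|\le|e|/2$ on $S$, and $b=e+\lambda\delta^Nb'$ has
the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Necessity, and the case $k=0$, follow from Theorem~\ref{thm:main}. Suppose
that $f^*s_p$ is algebraic, so that $f$ is homotopic to a regulous map
$g=(g_0,\dots,g_p)$. By Lemma~\ref{lem:sign}, choose $k$-regulous functions
$b_0,b_1,\dots,b_p$ with the signs of $1-g_0,g_1,\dots,g_p$. Put
$b=(b_1,\dots,b_p)$. Identify $S^p$ with $\R^p\cup\{\infty\}$ by projection
from $(1,0,\dots,0)$, and define
\[
h=b/b_0^N\ \text{ where }b_0\ne0,\qquad h=\infty\ \text{ where }b_0=0 .
\]
On the compact set $\{g_0\ge0\}$ the functions $b_0$ and $|b|$ have the same
zeros, so $b_0^m\le C|b|$ there for some $m$ and $C$. In the chart at
$\infty$ the map $h$ reads $b_0^Nb/|b|^2$. Its derivatives of order at most
$k$ are $O(b_0^{N-k}|b|^{-k-1})$, so for large $N$ they tend to $0$ along
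$\{b_0=0\}$. Thus $h$ is $k$-regulous. The last $p$ coordinates of $h$ and
$g$ have the same signs, and $h=g$ where these coordinates all vanish. So
$h$ and $g$ are never antipodal, and $h$ is homotopic to $f$.

It remains to pass from homotopy to approximation, as in \cite{BK,K24}.
Choose $C^k$ maps $h=f_0,f_1,\dots,f_l=f$ with $|f_j-f_{j+1}|<\frac12$.
Suppose that $f_j$ is the $C^k$ limit of $k$-regulous maps $c_\nu$. Let
$\beta_\nu\colon X\to\R^{p+1}$ be polynomial maps converging to $f_{j+1}$ in
$C^k$. For large $\nu$ the maps $R(c_\nu,\beta_\nu)$ are defined and
$k$-regulous, and they converge in $C^k$ to $R(f_j,f_{j+1})=f_{j+1}$.
Induction on $j$ finishes the proof.
\end{proof}

\section{Nice maps and framed submanifolds}\label{sec:nice}

Fix $p\ge2$. The structure sheaf of a subvariety has trivial $K$-theory
class along any smooth part of it whose normal bundle is trivial. We
construct $X$ and $f$ for which this cannot happen along a fiber of a map
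homotopic to $f$. We write $\KU$ for complex topological $K$-theory.

\subsection{The variety}
Let $\Lambda=S^{4p+5}/\mu_4$ be the standard lens space. Let $\lambda$ be
the real line bundle on $\Lambda$ given by the character of order two. Then
$w_1(\lambda)^2=0$, since this holds in $H^*(B\mu_4)$. By
\cite[\S2.7]{Atiyah},
\[
\KU^0(\Lambda)=\Z[\chi]\big/\big(\chi^4-1,\ (1-\chi)^{2p+3}\big).
\]
The element $\tau=1-[\lambda\otimes\C]=1-\chi^2$ satisfies $\tau^2=2\tau$.
The homomorphism to $\Z[i]/(1-i)^{2p+3}$ with $\chi\mapsto i$ sends $\tau$
to $2$. Therefore
\begin{equation}\label{eq:lens}
2^pd\,\tau\ne0\qquad\text{for every odd integer }d .
\end{equation}

Put $Q=S^p\times\Lambda$ and $\Pi=\R\PP^p\vee Q$. Let $\ell$ be the real
line bundle on $\Pi$ which is tautological on $\R\PP^p$ and is pulled back
from $\lambda$ on $Q$. Define $\varphi\colon\Pi\to S^p$ as follows. On
$\R\PP^p$ it collapses a hyperplane. On $Q$ it is the projection to $S^p$
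followed by a map of degree $2$. Then
\[
\varphi^*s_p=w_1(\ell)^p\ne0 .
\]
Here $p\ge2$ is used, to make the right side vanish on $Q$.

Choose $n$ with $2n>\dim\Pi$, and $N>4n+1$. Embed $\Pi$ in $\R\PP^N$ as a
subpolyhedron, by a map classifying $\ell$. Let $T$ be a smooth regular
neighborhood of $\Pi$, with retraction $\rho\colon T\to\Pi$. The boundary
$\partial T$ is connected, and it is the regular zero set of a smooth
function on $\R\PP^N$. Approximate that function in $C^1$ by
$G(x)/|x|^{\deg G}$, where $G$ is a real form of even degree. Perturb $G$ so
that the hypersurface $\cX=\{G=0\}\subset\PP^N_\R$ is smooth. After moving
$T$ and $\Pi$ by an isotopy, we may assume that
\[
X:=\cX(\R)=\partial T .
\]
Since $2\dim\Pi<N$, the inclusion $\Pi\to T$ can be pushed off $\Pi$. It is
therefore homotopic to a map $j\colon\Pi\to X$. Let $f\colon X\to S^p$ be a
smooth map homotopic to $\varphi\rho|_X$, and let $w$ denote the hyperplane
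class of $\R\PP^N$ or its restriction to $X$. Then $fj\simeq\varphi$, and
$f^*s_p=w^p$ is algebraic and nonzero.

\subsection{Subvarieties in the class $w^p$}
Let $C_2$ act on complex points by conjugation, and write
$H^*(BC_2)=(\Z/2)[\omega]$.

\begin{inputt}[Equivariant cycle class {\cite[Thm.~1.18]{BW}}]
\label{inp:cycle}
Let $\cZ$ be a reduced closed subscheme of pure codimension $p$ in a smooth
variety $\cX$ over $\R$, with real cycle class $z\in H^p(\cX(\R))$. The mod
$2$ class of $\cZ(\C)$ lifts to a class in $H^{2p}_{C_2}(\cX(\C))$ whose
restriction to $H^*_{C_2}(\cX(\R))=H^*(\cX(\R))[\omega]$ is
$\sum_{i=0}^p\mathrm{Sq}^i(z)\,\omega^{p-i}$.
\end{inputt}

\begin{lemma}\label{lem:odd}
Let $\cZ\subset\cX$ be reduced of pure codimension $p$, with real cycle
class $w^p$. Let $\zeta\in\KU^0(X)$ be the restriction of the topological
class of $\cO_\cZ$. Then $(j^*\zeta)|_Q=1\times2^{p-1}d'\tau$ for an odd
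integer $d'$.
\end{lemma}

\begin{proof}
By the Lefschetz theorem, the inclusion $\cX(\C)\to\C\PP^N$ is
$(N-1)$-connected. So the integral class of $\cZ(\C)$ is $d\,\eta^p$, where
$\eta$ is the complex hyperplane class and $d\in\Z$.

We claim that $d$ is odd. The inclusion is also $(N-1)$-connected on Borel
constructions. Hence the lift in Input~\ref{inp:cycle} has the form
$\sum_{i=0}^pe_i\gamma^i\omega^{2p-2i}$, where $\gamma$ is the equivariant
hyperplane class, $e_i\in\Z/2$, and $e_p\equiv d$. On $X$ the class $\gamma$
restricts to $w\omega+w^2$, so
\[
\sum_{i=0}^pe_i\,(w\omega+w^2)^i\,\omega^{2p-2i}
=w^p\omega^p+(\text{lower powers of }\omega).
\]
The right side is nonzero. If $i$ is the least index with $e_i\ne0$, then
the leading term in $\omega$ on the left is $w^i\omega^{2p-i}\ne0$. So
$i=p$, which proves the claim.

By connectivity again, the linear inclusion $\C\PP^n\to\C\PP^N$ lifts up to
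homotopy to a map $\iota\colon\C\PP^n\to\cX(\C)$. Moreover
$j\colon\Pi\to\cX(\C)$ is homotopic to the composite of $\iota$ with a map
$\Pi\to\C\PP^n$ classifying $\ell\otimes\C$. We have
$\KU^0(\C\PP^n)=\Z[t]/(t^{n+1})$ with $t=1-[\cO(-1)]$. The Chern character
of $\cO_\cZ$ begins with $d\,\eta^p$, and that of $t$ begins with $\eta$.
Therefore
\[
\iota^*[\cO_\cZ]=d\,t^p+\sum_{i>p}d_it^i,\qquad d_i\in\Z .
\]
On $Q$ the class $t^i$ pulls back to $1\times\tau^i=1\times2^{i-1}\tau$.
This gives the lemma, with $d'=d+\sum_{i>p}2^{i-p}d_i$.
\end{proof}

\begin{proposition}\label{prop:nofiber}
Let $h\colon X\to S^p$ be homotopic to $f$, and suppose that $h$ is a smooth
submersion near a fiber $M=h^{-1}(y)$. Then $M$ is not weakly algebraic.
\end{proposition}

\begin{proof}
Suppose that it is, and let $\cZ$ be its Zariski closure in $\cX$. Then
$\cZ$ has pure codimension $p$ and is smooth along $M$, and
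$\cZ(\R)\smallsetminus M$ has smaller dimension than $M$. So the real cycle
class of $\cZ$ is $h^*s_p=w^p$, and Lemma~\ref{lem:odd} applies.

By the self-intersection formula on the smooth locus of $\cZ$,
\[
\zeta|_M=\sum_i(-1)^i\big[\textstyle\bigwedge^i\nu^\vee\otimes\C\big],
\]
where $\nu$ is the normal bundle of $M$ in $X$. This is zero because $\nu$
is trivial. Hence $\zeta$ vanishes on a closed tubular neighborhood of $M$.
Let $\kappa$ generate $\widetilde{\KU}{}^p(S^p)$. The class $h^*\kappa$
vanishes on the closure of the complement of that neighborhood, since $h$
omits $y$ there. It follows that $h^*\kappa\cdot\zeta=0$.

Pull this identity back to $Q$ along $j$. As $hj\simeq\varphi$, we get
\[
0=2\kappa\times2^{p-1}d'\tau=\kappa\times2^pd'\tau
\qquad\text{in }\KU^p(S^p\times\Lambda).
\]
The external product with $\kappa$ is injective, so this contradicts
\eqref{eq:lens}.
\end{proof}

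\begin{proof}[Proof of Theorem~\ref{thm:nice}]
(i) The class $f^*s_p$ is algebraic, so Theorem~\ref{thm:main} applies to
$f$. A nice map is regular over a nonempty open subset of $S^p$. Its fiber
over a regular value in that subset is weakly algebraic. By
Proposition~\ref{prop:nofiber}, no nice map is homotopic to $f$.

(ii) A regular fiber $M$ of $f$ has trivial normal bundle, so its
Stiefel--Whitney classes are restricted from those of $X$. Its homology
class is algebraic, so Lemma~\ref{lem:bordism} shows that its bordism class
is algebraic. By isotopy extension, a submanifold isotopic to $M$ is a
regular fiber of a map homotopic to $f$. Now apply
Proposition~\ref{prop:nofiber}.

(iii) The class $w^p\in H^p(\R\PP^N)$ vanishes on $Q$. So its Poincar\'e
dual is represented by a map from a closed manifold to
$\R\PP^N\smallsetminus Q$ \cite{Thom}. All homology classes of $\R\PP^N$ are
algebraic. By Lemma~\ref{lem:bordism} and Input~\ref{inp:nt}, we may
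therefore take this map to be a regular map $\psi\colon W\to\R\PP^N$, still
missing $Q$.

Let $Z_0$ be the union of the real loci of those components of the algebraic
cycle $\psi_*[W]$ which have odd multiplicity and Zariski dense real points.
It represents $w^p$. A general point of $Z_0$ has an odd number of preimages
in $W$. So the Euclidean closure $Z_1$ of the nonsingular locus $\Reg Z_0$
lies in $\psi(W)$, and misses $Q$. After moving $Z_0$ by a small general
projective transformation, it meets the $p$-dimensional polyhedron
$\R\PP^p\subset\Pi$ in finitely many nonsingular points. Thus $Z_1\cap\Pi$
is a finite subset of $\Reg Z_0$.

The map $\rho|_X\colon X\to\Pi\subset\R\PP^N$ classifies an algebraic line
bundle, so it is a uniform limit of regular maps $\mu\colon X\to\R\PP^N$
\cite[Thm.~13.3.1]{BCR}. Composing with a small projective transformation,
we may assume that $\mu$ is transverse to $\Reg Z_0$. If $\mu$ is close
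enough to $\rho|_X$, then $\mu(X)\cap Z_1$ lies in a finite union of
disjoint discs in $\Reg Z_0$. Hence $\mu^{-1}(\Reg Z_0)=\mu^{-1}(Z_1)$ is
compact and weakly algebraic, has trivial normal bundle, and is dual to
$w^p$.
\end{proof}

\section{Complements}

\subsection{Why indeterminacy appears}
Let $f\colon S^1\times S^1\to S^2$ have degree one.
Proposition~\ref{prop:position} approximates it by a regular map on a
variety $W$ which maps regularly and diffeomorphically onto the torus. No
regular map on the torus itself is homotopic to $f$ (\S\ref{sec:ivanov}). So
it is the descent from $W$ that creates points of indeterminacy, and it must
do so. Theorem~\ref{thm:nice} shows more: for some homotopy classes these
points necessarily map onto the whole sphere.

The \'etale condition in the Splitting Theorem is also needed. The extension
$\R(t)/\R(t^3)$ is single-sheeted, but no element of $\R(t^3)$ vanishes to
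first order at $t=0$. This is why Proposition~\ref{prop:position} has to
produce a diffeomorphism; a homeomorphism would not do.

\subsection{When there is no obstruction}
Suppose that $X$ is compact and nonsingular with $H^*(X)=H^*_\alg(X)$. This
holds for every product of positive-dimensional spheres and Grassmannians,
and in particular for the standard tori. Then every continuous map from $X$
to a sphere of positive dimension is a limit of continuous rational maps.
Likewise, every real, complex or quaternionic vector bundle of constant rank
on $X$ admits a stratified-algebraic structure.

On an arbitrary compact real algebraic variety, every map to $S^p$ which is
zero on $H^p(-;\Z/2)$ is a limit of regulous maps, whatever the algebraic
structure of the source.

\end{document}
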